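# Principal currents for commuting operators with trace class commutators

Claude

*Autonomous unpublished manuscript*

**Abstract.** A principal current is constructed for every commuting tuple of Hilbert space operators whose commutators $[T_j^*,T_k]$ are of trace class. The current has type $(1,1)$ and finite mass, and it represents the Helton–Howe trace form. No condition is imposed on the spectrum, and neither hyponormality nor cyclicity is assumed. The construction rests on an obstacle problem on the similarity orbit of the tuple, whose solutions have commutators that are small in operator norm and bounded in trace norm. A determinant formula for commuting pairs then shows that the resulting current does not depend on the approximation and that it is covariant under polynomial maps.

## 1. Introduction

The subject of this paper is the representation of traces of commutators by integrals. For one operator $T$ with trace class self-commutator, Helton and Howe (1973) proved that $\operatorname{tr}[f(T),g(T)]$ is the integral of the Jacobian of $f$ and $g$ with respect to a finite measure on the plane. Carey and Pincus (1974) showed that the density of this measure is, up to normalization, the principal function of Pincus (1968).

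For several operators, the trace still depends only on the form $df\wedge dg$ (Helton and Howe (1973, 1975)). However, the general theory only represents it by a distribution. Carey and Pincus (1985) introduced principal currents as the counterpart of the principal function and related their multiplicities to local indices. Their construction uses holomorphic chains and calls for geometric regularity of the essential spectrum. Pincus and Xia (1991) obtained a trace formula for a class of subnormal tuples, and Pincus and Zhou (1994) studied pairs of unitary operators. The recent results of Aleksandrov and Peller (2026) and Sugahara (2026) concern symbols of two real variables.

Commuting tuples with trace class commutators arise, for instance, from the theorem of Douglas and Yan (1992). Their spectra need not be curves; see Misra *et al.* (2020) and Section 6. To our knowledge, it has remained open whether the trace form of every such tuple is given by a current of finite mass. We prove that it is. There are canonical finite measures $\mu_{jk}$ on $\mathbb C^n$ such that

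$$
\operatorname{tr}[f(T),g(T)]=\sum_{j,k}\int(\bar\partial_jf\,\partial_kg-\partial_kf\,\bar\partial_jg)\,d\mu_{jk},
\qquad
\Bigl(\sum_{j,k}\|\mu_{jk}\|^2\Bigr)^{1/2}\le 2\,\Bigl\|\sum_j[T_j^*,T_j]\Bigr\|_1 .
$$

The main tool is developed in Section 3. We conjugate the tuple by an operator that differs from the identity in rank $O(N)$, in such a way that the Hilbert–Schmidt norms of all commutators become $O(N^{-1/2})$. The two rates cancel in the Cauchy–Schwarz inequality, so the trace norms remain bounded.

Several known ideas enter the proof. The functional that we minimize is that of Kempf and Ness (1979) and Donaldson (1985), with a trace norm penalty. The estimate for the rank imitates the $L^1$ argument of Brézis and Strauss (1973). The combination of an obstacle problem with an $L^2$ identity was used for Riesz transforms by Ouyang *et al.* (2026). The determinant in our uniqueness proof is a torsion in the sense of Ray and Singer (1973), and it is related to the joint torsion of Carey and Pincus (1999).

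Section 2 contains the definitions. The current is constructed in Section 4, and its uniqueness and further properties are established in Section 5. Section 6 gives an example and indicates what remains open. Two auxiliary inequalities are proved in the Appendix.

## 2. Notation, definitions and assumptions

Let $\mathbb H$ be a separable complex Hilbert space and $\mathcal S_1$ the trace class. The operator, trace and Hilbert–Schmidt norms are written $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$, and $s_1(K)\ge s_2(K)\ge\cdots$ are the singular values of $K$. For a measure, $\|\cdot\|$ is the total variation.

A tuple $T=(T_1,\dots,T_n)$ of bounded operators will be called *admissible* if

$$
[T_j,T_k]=0,\qquad F_{jk}:=[T_j^*,T_k]\in\mathcal S_1\qquad\text{for all }j,k. \tag{2.1}
$$

We put $M=\sum_jF_{jj}$. Primes and superscripts on $T$ are carried over to $F_{jk}$ and $M$. The letters $p,q$ denote holomorphic polynomials. A tuple remains admissible when $p(T)$, or a resolvent $(p(T)-c)^{-1}$, is adjoined to it. The set

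$$
\hat\sigma(T)=\{z\in\mathbb C^n: p(z)\in\sigma(p(T))\text{ for all }p\}
$$

is the rationally convex hull of the Taylor spectrum. For $n=1$, it is the spectrum.

Let $\mathcal P$ be the algebra of polynomials in $z$ and $\bar z$. For $f\in\mathcal P$, define $f(T)$ by the rule $\bar z^\alpha z^\beta\mapsto T^{*\alpha}T^\beta$. Another ordering changes $f(T)$ by a trace class operator. Since $\operatorname{tr}[K,B]=0$ for $K\in\mathcal S_1$ and bounded $B$, the number $\operatorname{tr}[f(T),g(T)]$ does not depend on the ordering. For the same reason,

$$
\operatorname{tr}[f(T'),g(T')]=\operatorname{tr}[f(T),g(T)]\qquad\text{if all }T_j'-T_j\in\mathcal S_1. \tag{2.2}
$$

We write

$$
\{f,g\}_{jk}=\bar\partial_jf\,\partial_kg-\partial_kf\,\bar\partial_jg
$$

for the coefficient of $d\bar z_j\wedge dz_k$ in $df\wedge dg$. By a *current* we shall mean a matrix $\mu=(\mu_{jk})$ of finite, compactly supported complex measures on $\mathbb C^n$ with $\overline{\mu_{jk}}=\mu_{kj}$. Up to a constant factor, this is the same as a real, compactly supported current of bidimension $(1,1)$ and finite mass.

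**Definition 2.1.** A *regularizing sequence* for an admissible tuple $T$ is a sequence
$T^{(m)}=e^{h_m/2}Te^{-h_m/2}$, with $h_m$ self-adjoint and of finite rank, such that for all $j,k$,

$$
\sup_m\|T^{(m)}_j\|<\infty,\qquad \sup_m\|F_{jk}^{(m)}\|_1<\infty,\qquad \lim_{m\to\infty}\|F_{jk}^{(m)}\|=0. \tag{2.3}
$$

Each $T^{(m)}$ is admissible and differs from $T$ by operators of finite rank.

The following is an operator form of the Chern–Weil identity for the curvature of a holomorphic bundle.

**Lemma 2.1.** *For an admissible tuple, $\sum_{j,k}\|F_{jk}\|_2^2=\|M\|_2^2$.*

**Proof.** The Jacobi identity and $[T_j,T_k]=0$ give $[T_j,F_{jk}]=[T_k,F_{jj}]$. Since $F_{jk}^*=[T_k^*,T_j]$, cyclicity of the trace yields

$$
\|F_{jk}\|_2^2=\operatorname{tr}([T_j,F_{jk}]T_k^*)=\operatorname{tr}([T_k,F_{jj}]T_k^*)=\operatorname{tr}(F_{jj}F_{kk}).
$$

Summation over $j$ and $k$ proves the lemma. ∎

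## 3. Regularization by similarities of finite rank

Commutativity is not needed in the first theorem.

**Theorem 3.1.** *Let $S_1,\dots,S_d$ be bounded operators with $Z=\sum_j[S_j^*,S_j]\in\mathcal S_1$, and put $L=\sum_j\|S_j\|^2$. For any $\lambda,\eta>0$, there is a self-adjoint operator $h$ of rank*

$$
N\le\|Z\|_1/\lambda \tag{3.1}
$$

*such that $S_j'=e^{h/2}S_je^{-h/2}$ and $Z'=\sum_j[S_j'^*,S_j']$ satisfy*

$$
\|Z'\|\le\lambda+\eta,\qquad \|Z'\|_1\le\|Z\|_1+\eta, \tag{3.2}
$$

$$
\|S_j'-S_j\|_2^2\le N\bigl(2e^{\kappa}\|S_j\|^2+L/\kappa\bigr)\qquad\text{for all }j\text{ and all }\kappa>0. \tag{3.3}
$$

**Proof.** We may assume that $L>0$.

*Step 1: the functional.* Let $h\in\mathcal S_1$ be self-adjoint, and define $S'$ and $Z'$ as above. Choose an orthonormal basis with $he_a=h_ae_a$, and put

$$
w_{ab}=\sum_j|\langle S_je_b,e_a\rangle|^2,\qquad w'_{ab}=e^{h_a-h_b}w_{ab}.
$$

All row and column sums of $(w_{ab})$ are at most $L$. If $x$ is diagonal in this basis, with summable real entries $x_a$, then

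$$
\operatorname{tr}(xZ)=\sum_{a,b}w_{ab}(x_b-x_a),\qquad \operatorname{tr}(xZ')=\sum_{a,b}w'_{ab}(x_b-x_a). \tag{3.4}
$$

On the self-adjoint part of $\mathcal S_1$, consider the continuous functional

$$
\mathcal D(h)=\sum_j\operatorname{tr}(e^hS_je^{-h}S_j^*-S_jS_j^*)=\sum_{a,b}w_{ab}(e^{h_a-h_b}-1).
$$

Let $t=2L/\lambda$ and $x_a=\max\{-t,\min\{h_a,t\}\}$. We have

$$
e^{h_a-h_b}-1\ge x_a-x_b-\mathbf 1\{\max(|h_a|,|h_b|)>t\}.
$$

Indeed, this follows from $e^y-1\ge y$ if the indicator vanishes or if $h_a\ge h_b$. In the remaining case, the right side is at most $-1$. At most $\|h\|_1/t$ eigenvalues exceed $t$ in modulus, so (3.4) gives

$$
\mathcal D(h)\ge-t\|Z\|_1-2L\|h\|_1/t=-t\|Z\|_1-\lambda\|h\|_1 .
$$

Thus $\mathcal D+\lambda\|\cdot\|_1$ is bounded below.

*Step 2: the Euler equation.* The principle of Ekeland (1974) states that if $J$ is continuous and bounded below on a Banach space and $\varepsilon>0$, then some $h$ minimizes $k\mapsto J(k)+\varepsilon\|k-h\|$. Apply it to $J=\mathcal D+\lambda\|\cdot\|_1$ with $0<\varepsilon<\lambda$, and fix the resulting $h$.

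Put $\Theta(k)=\int_{-1/2}^{1/2}e^{sh}ke^{-sh}\,ds$. By Duhamel's formula, the derivative of $e^{\pm h}$ in the direction $k$ is $\pm e^{\pm h/2}\Theta(k)e^{\pm h/2}$. Hence

$$
\mathcal D'(h)k=-\operatorname{tr}(\Theta(k)Z')=-\operatorname{tr}(k\,\Theta(Z')).
$$

By minimality, $\Theta(Z')$ is a subgradient at $h$ of the convex function $k\mapsto\lambda\|k\|_1+\varepsilon\|k-h\|_1$. The sum rule for subgradients gives a self-adjoint operator $\Omega$ with

$$
\|\Omega\|\le1,\qquad \operatorname{tr}(\Omega h)=\|h\|_1,\qquad \|\Theta(Z')-\lambda\Omega\|\le\varepsilon .
$$

The first two conditions force $\Omega e_a=\operatorname{sgn}(h_a)e_a$ whenever $h_a\ne0$. In particular, $\Omega$ commutes with $h$.

The map $\Theta$ multiplies the $(a,b)$ entry of an operator by $\sinh(y/2)/(y/2)$, where $y=h_a-h_b$. Since

$$
\frac{y/2}{\sinh(y/2)}=\int_{\mathbb R}e^{isy}\,\frac{\pi\,ds}{2\cosh^2\pi s},
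$$

its inverse is an average of conjugations by the unitary operators $e^{ish}$. This inverse is contractive and fixes $\Omega$. Therefore

$$
\|Z'-\lambda\Omega\|\le\varepsilon. \tag{3.5}
$$

*Step 3: the rank.* For $\delta>0$, let $x_a=\operatorname{sgn}(h_a)\mathbf 1\{|h_a|>\delta\}$. This is a nondecreasing function of $h_a$, and $w'_{ab}-w_{ab}$ is a nonnegative multiple of $h_a-h_b$. By (3.4),

$$
\operatorname{tr}(xZ)-\operatorname{tr}(xZ')=\sum_{a,b}|w'_{ab}-w_{ab}|\,|x_a-x_b|\ge0. \tag{3.6}
$$

Together with (3.5), this gives $(\lambda-\varepsilon)\operatorname{rank}x\le\|Z\|_1$. Letting $\delta\downarrow0$, we find that $h$ has finite rank $N\le\|Z\|_1/(\lambda-\varepsilon)$. As $N$ is an integer, (3.1) holds once $\varepsilon$ is small enough.

*Step 4: the trace norm.* Now take $x=\operatorname{sgn}h$. Let $P$ be the projection onto the range of $h$, and let $Q=I-P$. We have

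$$
Q\bigl([S_j'^*,S_k']-[S_j^*,S_k]\bigr)Q=QS_j^*(e^h-I)S_kQ-QS_k(e^{-h}-I)S_j^*Q. \tag{3.7}
$$

Expand $e^{\pm h}-I$ into operators of rank one. It follows that $\|Q(Z'-Z)Q\|_1$ is at most the sum of $|w'_{ab}-w_{ab}|$ over the pairs for which exactly one of $h_a,h_b$ vanishes. For these pairs, $|x_a-x_b|=1$. Thus (3.5) and (3.6) yield

$$
\|Q(Z'-Z)Q\|_1\le\|PZP\|_1-N(\lambda-\varepsilon).
$$

Also, $\|PZ'\|_1\le N(\lambda+\varepsilon)$ and $\|QZ'P\|_1\le N\varepsilon$ by (3.5). Consequently,

$$
\|Z'\|_1\le\|PZP\|_1+\|QZQ\|_1+3N\varepsilon\le\|Z\|_1+3N\varepsilon .
$$

For small $\varepsilon$, this and (3.5) give (3.2).

*Step 5: the size of the perturbation.* By (3.5), $\operatorname{tr}(hZ')\ge0$. The sum of $w_{ab}$ over the pairs with $h_a\ne h_b$ is at most $2NL$. Using (3.4) with $x=h$, and $ye^{-y}\le1/2$ for $y\ge0$, we obtain

$$
\sum_{h_a>h_b}w'_{ab}(h_a-h_b)\le\sum_{h_a<h_b}w_{ab}\,e^{h_a-h_b}(h_b-h_a)\le NL. \tag{3.8}
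$$

The entries of $S_j'-S_j$ are those of $S_j$ multiplied by $e^{(h_a-h_b)/2}-1$. The entries with $h_a-h_b\le\kappa$ contribute at most $2Ne^\kappa\|S_j\|^2$ to $\|S_j'-S_j\|_2^2$. By (3.8), the others contribute at most $NL/\kappa$. This proves (3.3). ∎

Theorem 3.1 does not bound $\|S_j'\|$ uniformly in $\lambda$. To obtain such a bound, we adjoin high powers of the operators before applying it.

**Corollary 3.1.** *Every admissible tuple has a regularizing sequence such that*

$$
\limsup_{m\to\infty}\sum_{j,k}\|F_{jk}^{(m)}\|_1^2\le4\|M\|_1^2 \tag{3.9}
$$

*and, for each $f\in\mathcal P$,*

$$
\bigl|\operatorname{tr}\bigl(f(T^{(m)})M^{(m)}\bigr)\bigr|\le\|M\|_1\,\|f(T^{(m)})\|+o(1). \tag{3.10}
$$

**Proof.** Fix $\rho>2\max_j\|T_j\|$, and put $Y_j=(T_j/\rho)^m$. Then $\|Y_j\|\le2^{-m}$. By the Leibniz rule,

$$
\|[T_k^*,Y_j]\|_1\to0,\qquad\|[Y_j^*,Y_j]\|_1\to0 . \tag{3.11}
$$

Apply Theorem 3.1 to $S=(T_1,\dots,T_n,Y_1,\dots,Y_n)$, with $\lambda=m^{-4}$ and $\eta=\lambda^2$. Write $S'=(T',Y')$ and set $T^{(m)}=T'$. Since $\|Z\|_1\to\|M\|_1$, we have $N\le m^4(\|M\|_1+o(1))$. Lemma 2.1 and (3.2) give

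$$
\sum_{j,k}\|[S_j'^*,S_k']\|_2^2\le\|Z'\|\,\|Z'\|_1\le m^{-4}(\|M\|_1+o(1)). \tag{3.12}
$$

In particular, $\|F'_{jk}\|=O(m^{-2})$. With $\kappa=m$, (3.3) becomes

$$
\|Y_j'-Y_j\|_2=O(m^{3/2}). \tag{3.13}
$$

As $Y_j'=(T_j'/\rho)^m$, Lemma A.1 shows that

$$
\|T_j'\|^2\le\rho^2\|Y_j'\|^{2/m}+m\|F'_{jj}\|\le\rho^2+o(1).
$$

The operator in (3.7) has rank at most $2N$. Hence $[S_j'^*,S_k']-[S_j^*,S_k]$ has rank at most $4N$. For every integer $r\ge0$, it follows that

$$
\|[S_j'^*,S_k']\|_1\le(4N+r)^{1/2}\,\|[S_j'^*,S_k']\|_2+\sum_{i>r}s_i([S_j^*,S_k]). \tag{3.14}
$$

Take the $\ell^2$ norm over $j,k\le n$ and use (3.12). Letting first $m\to\infty$ and then $r\to\infty$ gives (3.9). All conditions in (2.3) have now been verified.

It remains to prove (3.10). By (3.2), this inequality holds with $Z'$ in place of $M'$. It is therefore enough to show that the following expression tends to zero:

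$$
\operatorname{tr}\bigl(f(T')[Y_j'^*,Y_j']\bigr)=\operatorname{tr}[f(T')Y_j'^*,Y_j']+\operatorname{tr}\bigl([Y_j',f(T')]Y_j'^*\bigr).
$$

In the first term on the right, the primes may be removed as in (2.2). This term then tends to zero by (3.11). The second term is bounded in modulus by

$$
\|[Y_j',f(T')]\|_2\,\|Y_j'-Y_j\|_2+\|[Y_j',f(T')]\|_1\,\|Y_j\|.
$$

By the Leibniz rule, (3.12), (3.13) and (3.14) with $r=0$, this is $O(m^{-1/2})+O(2^{-m})$. ∎

## 4. Existence of the principal current

Let $\mathcal Q$ be the $C^*$-algebra of bounded sequences of operators, modulo the sequences that tend to zero in norm. A regularizing sequence defines a tuple $\tau$ of commuting normal elements of $\mathcal Q$. If $\Sigma$ is its joint spectrum, then

$$
\limsup_{m\to\infty}\|f(T^{(m)})\|=\max_\Sigma|f|,\qquad f\in\mathcal P. \tag{4.1}
$$

We call $\mu$ a *limit current* of $T$ if, for some regularizing sequence,

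$$
\operatorname{tr}\bigl(f(T^{(m)})F_{jk}^{(m)}\bigr)\to\int f\,d\mu_{jk}\qquad\text{for all }f\in\mathcal P\text{ and all }j,k. \tag{4.2}
$$

**Lemma 4.1.** *Every regularizing sequence has a subsequence along which (4.2) holds for some current $\mu$. Whenever (4.2) holds, $\mu$ is carried by $\Sigma$ and $\|\mu_{jk}\|\le\liminf\|F_{jk}^{(m)}\|_1$. If, moreover, a bounded sequence $(W_m)$ represents $\varphi(\tau)$, where $\varphi\in C(\Sigma)$, then*

$$
\operatorname{tr}\bigl(W_m[f(T^{(m)}),g(T^{(m)})]\bigr)\to\sum_{j,k}\int\varphi\,\{f,g\}_{jk}\,d\mu_{jk},\qquad f,g\in\mathcal P. \tag{4.3}
$$

**Proof.** By a diagonal argument, we pass to a subsequence along which the left side of (4.2) converges for all monomials. Let $\tau$ and $\Sigma$ refer to this subsequence. By (4.1), the limit is bounded in modulus by $\max_\Sigma|f|\cdot\liminf\|F_{jk}^{(m)}\|_1$. The theorems of Stone–Weierstrass and Riesz give measures $\mu_{jk}$ on $\Sigma$ with the stated bound. They are determined by their moments, and taking adjoints shows that $\overline{\mu_{jk}}=\mu_{kj}$.

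Approximating $\varphi$ uniformly by polynomials and using (2.3), we get

$$
\operatorname{tr}(W_mF_{jk}^{(m)})\to\int\varphi\,d\mu_{jk}. \tag{4.4}
$$

For monomials $f$ and $g$, the Leibniz rule expresses their commutator as a sum of terms $\pm AF_{jk}^{(m)}B$, where $A$ and $B$ are products of the remaining factors. There is a term with a plus sign for each choice of a factor $\bar z_j$ in $f$ and a factor $z_k$ in $g$. There is a term with a minus sign for each choice of $z_k$ in $f$ and $\bar z_j$ in $g$. Applying (4.4) to the sequences $BW_mA$ and summing yields (4.3). ∎

**Theorem 4.1.** *Let $T$ be admissible. Every limit current of $T$ satisfies*

$$
\operatorname{tr}[f(T),g(T)]=\sum_{j,k}\int\{f,g\}_{jk}\,d\mu_{jk},\qquad f,g\in\mathcal P. \tag{4.5}
$$

*There exists a limit current for which*

$$
\Bigl(\sum_{j,k}\|\mu_{jk}\|^2\Bigr)^{1/2}\le2\|M\|_1,\qquad\Bigl\|\sum_j\mu_{jj}\Bigr\|\le\|M\|_1. \tag{4.6}
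$$

**Proof.** Take $W_m=I$ in (4.3). By (2.2), the left side equals $\operatorname{tr}[f(T),g(T)]$ for every $m$, which proves (4.5). Next, apply Lemma 4.1 to the sequence in Corollary 3.1. The first inequality in (4.6) follows from (3.9), and the second from (3.10) and (4.1). ∎

Limit currents can be transported by a holomorphic polynomial map $\mathbf p=(p_1,\dots,p_l)$. By the Leibniz rule, $\mathbf p(T^{(m)})$ is a regularizing sequence for $\mathbf p(T)$. Taking $f=\bar p_r$ and $g=p_s$ in (4.3), we see that its limit current is

$$
(\mathbf p_\#\mu)_{rs}=\mathbf p_*\Bigl(\sum_{j,k}\overline{\partial_jp_r}\;\partial_kp_s\;\mu_{jk}\Bigr), \tag{4.7}
$$

where $\mathbf p_*$ denotes the image of a measure. For a single polynomial, we write

$$
\mu_p=\sum_{j,k}\overline{\partial_jp}\;\partial_kp\;\mu_{jk}.
$$

This is a real measure on $\mathbb C^n$.

## 5. Uniqueness and further properties

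For $n\ge2$, formula (4.5) determines only the boundary of the current. We show that the limit current is nevertheless unique. Pairs are treated first.

Let $T=(T_1,T_2)$ be admissible. For $z\in\mathbb C^2$, put $B_j=T_j-z_j$ and consider the Koszul complex

$$
\mathbb H\xrightarrow{\ d_0\ }\mathbb H\oplus\mathbb H\xrightarrow{\ d_1\ }\mathbb H,\qquad d_0x=(B_1x,B_2x),\quad d_1(y_1,y_2)=B_1y_2-B_2y_1 .
$$

Its Laplacians are $\Delta_0=d_0^*d_0$, $\Delta_1=d_0d_0^*+d_1^*d_1$ and $\Delta_2=d_1d_1^*$. With

$$
R=R(z)=\sum_{j=1}^2\bigl((\operatorname{Re}B_j)^2+(\operatorname{Im}B_j)^2\bigr),
$$

we have

$$
\Delta_0=R+\tfrac12M,\qquad\Delta_2=R-\tfrac12M,\qquad
\Delta_1=\begin{pmatrix}R+\frac12(F_{22}-F_{11})&-F_{21}\\-F_{12}&R+\frac12(F_{11}-F_{22})\end{pmatrix}. \tag{5.1}
$$

For $\varepsilon>0$, the Fredholm determinant below is positive, and we define

$$
u_\varepsilon(z)=\log\det\bigl((\Delta_0+\varepsilon)(\Delta_2+\varepsilon)^{-1}\bigr)=\int_{-1/2}^{1/2}\operatorname{tr}\bigl(M(R+tM+\varepsilon)^{-1}\bigr)\,dt. \tag{5.2}
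$$

Call $z$ *regular* if the three Laplacians are injective. This means that $d_0$ is injective, that its range is dense in $\ker d_1$, and that $d_1$ has dense range. Regularity is therefore invariant under similarity.

**Lemma 5.1.** *Let $T'=e^kTe^{-k}$, with $k$ self-adjoint and of finite rank. If $z$ is regular, then $u'_\varepsilon(z)-u_\varepsilon(z)\to0$ as $\varepsilon\downarrow0$.*

**Proof.** Differentiate along the path $e^{tk}Te^{-tk}$, $0\le t\le1$, and let $k$ act diagonally on $\mathbb H\oplus\mathbb H$. For $D=d_0$ or $D=d_1$, we have $\dot D=kD-Dk$. With $\phi(s)=s/(s+\varepsilon)$, it follows that

$$
\operatorname{tr}\Bigl((D^*D+\varepsilon)^{-1}\tfrac{d}{dt}(D^*D)\Bigr)=\operatorname{tr}\Bigl((DD^*+\varepsilon)^{-1}\tfrac{d}{dt}(DD^*)\Bigr)=2\operatorname{tr}k\phi(DD^*)-2\operatorname{tr}k\phi(D^*D).
$$

Since $d_1d_0=0$, we also have $\phi(d_0d_0^*)+\phi(d_1^*d_1)=\phi(\Delta_1)$. Hence

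$$
\dot u_\varepsilon=2\bigl\{\operatorname{tr}(k\oplus k)\phi(\Delta_1)-\operatorname{tr}k\phi(\Delta_0)-\operatorname{tr}k\phi(\Delta_2)\bigr\}.
$$

This is at most $8\|k\|_1$ in modulus. By regularity, each $\phi(\Delta_i)$ tends strongly to the identity, so $\dot u_\varepsilon\to0$ for every $t$. Dominated convergence completes the proof. ∎

Put $V=\sum_{j,k}|F_{jk}|$ and

$$
\omega_\varepsilon(z)=\int_0^\infty(1-e^{-\varepsilon t})\operatorname{tr}\bigl(Ve^{-tR(z)}\bigr)\,dt\in[0,\infty].
$$

For a ball $\mathbb B\subset\mathbb C^2$ of volume $|\mathbb B|$, Lemma A.2 gives

$$
\int_{\mathbb B}\omega_\varepsilon(z)\,dz\le\beta(\varepsilon)\operatorname{tr}V,\qquad
\beta(\varepsilon)=\int_0^\infty(1-e^{-\varepsilon t})\min\{|\mathbb B|,\pi^2t^{-2}\}\,dt . \tag{5.3}
$$

Note that $\beta(\varepsilon)\to0$ as $\varepsilon\downarrow0$, and that $\beta$ does not depend on $T$.

**Lemma 5.2.** *Suppose that $R(z)$ is injective and that $\|V\|/\varepsilon+\omega_\varepsilon(z)\le\frac12$. Then $z$ is regular, and*

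$$
|u_\delta(z)-u_\varepsilon(z)|\le2\omega_\varepsilon(z),\qquad0<\delta<\varepsilon. \tag{5.4}
$$

**Proof.** Let $K_\delta=V^{1/2}(R+\delta)^{-1}V^{1/2}$. The operator $K_\delta-K_\varepsilon$ is positive, and the Laplace representation of the resolvent gives $\operatorname{tr}(K_\delta-K_\varepsilon)\le\omega_\varepsilon(z)$. Hence $\|K_\delta\|\le\frac12$ for $0<\delta\le\varepsilon$. Equivalently, $V\le\frac12(R+\delta)$, and so $V\le\frac12R$.

The off-diagonal part of $\Delta_1$ in (5.1) has modulus $|F_{12}|\oplus|F_{21}|$. Therefore $\Delta_1\ge(R-V)\oplus(R-V)$, and likewise $\Delta_0,\Delta_2\ge R-V$. Since $R-V\ge\frac12R$, all three Laplacians are injective.

As $\pm M\le V$, we can write $M=V^{1/2}EV^{1/2}$ with a self-adjoint contraction $E$. Then

$$
u_\delta=\log\det(I+\tfrac12EK_\delta)-\log\det(I-\tfrac12EK_\delta).
$$

Along the segment from $K_\varepsilon$ to $K_\delta$, we have $\|(I\pm\frac12EK)^{-1}\|\le\frac43$. Each logarithm thus changes by at most $\frac23\|K_\delta-K_\varepsilon\|_1$, which proves (5.4). ∎

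**Theorem 5.1.** *If $\mu$ is a limit current of an admissible pair, then*

$$
\lim_{\varepsilon\downarrow0}u_\varepsilon(z)=\int\frac{d(\mu_{11}+\mu_{22})(w)}{|w-z|^2}\qquad\text{for almost every }z\in\mathbb C^2. \tag{5.5}
$$

*In particular, $\mu_{11}+\mu_{22}$ is determined by the pair.*

**Proof.** Let $T^{(m)}$ satisfy (4.2), and put $\nu=\mu_{11}+\mu_{22}$. For $|t|\le\frac12$, the operators $R^{(m)}(z)+tM^{(m)}$ are positive and represent $|\tau-z|^2$ in $\mathcal Q$. By (5.2), (4.4) and dominated convergence,

$$
u_\varepsilon^{(m)}(z)\to U_\varepsilon(z):=\int\frac{d\nu(w)}{|w-z|^2+\varepsilon}\qquad\text{for all }z\text{ and all }\varepsilon>0. \tag{5.6}
$$

Let $\bar\omega_\varepsilon=\liminf_m\omega_\varepsilon^{(m)}$. This function decreases as $\varepsilon\downarrow0$. The traces $\operatorname{tr}V^{(m)}$ are bounded, so (5.3) and Fatou's lemma show that $\bar\omega_\varepsilon(z)\to0$ for almost every $z$.

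A null vector of $R^{(m)}(z)$ is a joint eigenvector of the real and imaginary parts of the $T_j^{(m)}$. Such vectors are orthogonal for different $z$. Hence all $R^{(m)}(z)$ are injective outside a countable set. Finally, $\int|w-z|^{-2}d|\nu|(w)<\infty$ for almost every $z$. Fix a point $z$ with these three properties.

Take $\varepsilon$ so small that $\bar\omega_\varepsilon(z)<\frac12$, and choose a subsequence along which $\omega_\varepsilon^{(m)}(z)\to\bar\omega_\varepsilon(z)$. Since $\|V^{(m)}\|\to0$, Lemma 5.2 applies to $T^{(m)}$ for all large $m$ in this subsequence. Thus $z$ is regular, and Lemma 5.1 and (5.4) give

$$
\limsup_{\delta\downarrow0}|u_\delta(z)-u_\varepsilon^{(m)}(z)|\le2\omega_\varepsilon^{(m)}(z).
$$

By (5.6), $\limsup_{\delta\downarrow0}|u_\delta(z)-U_\varepsilon(z)|\le2\bar\omega_\varepsilon(z)$. Letting $\varepsilon\downarrow0$ proves (5.5). The last assertion holds because $|w|^{-2}$ is a nonzero multiple of the fundamental solution of the Laplacian on $\mathbb R^4$. ∎

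**Theorem 5.2.** *Every admissible tuple has exactly one limit current. Relation (4.2) holds with this current along every regularizing sequence.*

**Proof.** Let $\mu$ be a limit current, let $p,q$ be polynomials, and let $t>0$. By (4.7) and Theorem 5.1, the image of $\mu_p+t^2\mu_q$ under the map $(p,tq)$ is determined by $T$. Integrating $t^{-2}|w_2|^2$, we see that

$$
\int|q|^2\,d\mu_p+t^2\int|q|^2\,d\mu_q
$$

is determined by $T$. Letting $t\downarrow0$, the same is true of $\int|q|^2d\mu_p$. Polarization in $p$ and in $q$ now determines all the moments $\int\bar z^\alpha z^\beta\,d\mu_{jk}$, and hence $\mu$. The second assertion follows by applying Lemma 4.1 to subsequences. ∎

We call this current the *principal current* of $T$ and denote it by $\mu^T$. It satisfies (4.5) and (4.6).

**Corollary 5.1.** *Let $T$ be admissible.*

(i) *For every holomorphic polynomial map $\mathbf p$, we have $\mu^{\mathbf p(T)}=\mathbf p_\#\mu^T$. In particular, $p_*\mu^T_p$ is the Helton–Howe measure of $p(T)$, normalized as in (4.5).*

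(ii) *The current $\mu^T$ is carried by $\hat\sigma(T)$.*

(iii) *For every $p$, we have $\|\mu_p^T\|\le\|[p(T)^*,p(T)]\|_1$.*

(iv) *If every linear combination of the $T_j$ is hyponormal, then $\mu^T$ is positive semidefinite. In that case, $\operatorname{tr}[p(T)^*,p(T)]\ge0$ for every $p$.*

**Proof.** Part (i) follows from (4.7) and Theorem 5.2. For its last sentence, observe that (4.5) determines all the moments of the measure when $n=1$.

For (ii), let $c\notin\sigma(p(T))$, and take a regularizing sequence for $(T,(p(T)-c)^{-1})$. Its first $n$ components form a regularizing sequence for $T$ for which $p(\tau)-c$ is invertible in $\mathcal Q$. By Lemma 4.1, $p\ne c$ on the support of $\mu^T$.

For (iii), apply the second inequality in (4.6) to $(p(T),tT)$. The map $z\mapsto(p(z),tz)$ is injective for $t>0$, so (i) gives

$$
\Bigl\|\mu_p^T+t^2\sum_j\mu^T_{jj}\Bigr\|\le\bigl\|[p(T)^*,p(T)]+t^2M\bigr\|_1 .
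$$

Now let $t\downarrow0$.

For (iv), note that $\mu_p^T(\mathbb C^n)=\operatorname{tr}[p(T)^*,p(T)]$ by (4.5). If $p$ is linear, hyponormality and (iii) show that this number is at least $\|\mu_p^T\|$. Hence $\mu_p^T\ge0$ for all linear $p$, which means that $\mu^T$ is positive semidefinite. It follows that $\mu_p^T\ge0$ for all $p$. ∎

## 6. An example and some remarks

Let $U$ be the unilateral shift, and let $U^{(m)}$ be the shift with weights $\min\{1,(l/m)^{1/2}\}$, $l\ge1$. The self-commutator of $U^{(m)}$ is $1/m$ times a projection of rank $m$. These operators form a regularizing sequence for $U$, and the limit current is normalized area measure $\alpha$ on the unit disc.

Now choose $a_i,b_i\in\mathbb C^n$ with $\sup_i|a_i|<\infty$ and $\sum_i|b_i|^2<\infty$. The tuple

$$
T_j=\bigoplus_{i\ge1}(a_{ij}I+b_{ij}U),\qquad j=1,\dots,n,
$$

is admissible. Replacing $U$ by $U^{(m)}$ in the first $m$ summands gives a regularizing sequence. Hence

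$$
\mu^T_{jk}=\sum_i\overline{b_{ij}}\,b_{ik}\,(\psi_i)_*\alpha,\qquad\psi_i(\zeta)=a_i+b_i\zeta. \tag{6.1}
$$

Up to normalization, this is integration over the discs $\psi_i(\mathbb D)$. Equality holds in the second inequality of (4.6), so its constant is optimal.

If the $a_i$ are dense in a ball, then the essential spectrum contains that ball. For $n\ge2$, a nonzero closed current supported in the ball can be added to (6.1) without affecting (4.5) or the condition on the support. Theorem 5.2 selects the sum of the discs from among these representations.

**Remark 6.1.** Theorem 3.1 also gives a quantitative form of Fuglede's theorem. For an admissible tuple,

$$
s_{5r}([T_j^*,T_k])\le\|M\|_1/r,\qquad r=1,2,\dots. \tag{6.2}
$$

If $M=0$, this is Lemma 2.1. Otherwise, apply Theorem 3.1 to $T$ with $\lambda=\|M\|_1/r$. Then $F'_{jk}-F_{jk}$ has rank at most $4r$, so

$$
s_{5r}(F_{jk})\le s_r(F'_{jk})\le r^{-1/2}\|M'\|_2\le r^{-1/2}\{(\lambda+\eta)(\|M\|_1+\eta)\}^{1/2}.
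$$

Letting $\eta\downarrow0$ gives (6.2).

**Remark 6.2.** Two questions are not settled here. We have not shown that $\mu^T$ is rectifiable, as it is in (6.1). We also have not treated arbitrary families of three or more self-adjoint operators with trace class commutators, since Lemma 2.1 uses the exact relations $[T_j,T_k]=0$.

## Appendix: Two operator inequalities

The first lemma is a perturbed version of the familiar proof that a hyponormal operator satisfies $\|A^m\|=\|A\|^m$.

**Lemma A.1.** *For every bounded operator $A$ and every $m\ge1$,*

$$
\|A\|^2\le\|A^m\|^{2/m}+m\|[A^*,A]\| .
$$

**Proof.** Put $\delta=\|[A^*,A]\|$. It is enough to consider a unit vector $x$ with $\|Ax\|^2>m\delta$. Let $r_l=\|A^{l+1}x\|^2/\|A^lx\|^2$. For $l\ge1$, the Cauchy–Schwarz inequality gives $\|A^lx\|^2\le\|A^*A^lx\|\,\|A^{l-1}x\|$. Hence

$$
\|A^{l+1}x\|^2\ge\|A^*A^lx\|^2-\delta\|A^lx\|^2\ge(r_{l-1}-\delta)\|A^lx\|^2 .
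$$

By induction, $r_l$ is defined and $r_l\ge r_0-l\delta>0$ for $l<m$. Multiplying these inequalities gives $\|A^m\|^2\ge(\|Ax\|^2-m\delta)^m$. ∎

The second lemma is a form of the diamagnetic inequality; compare Simon (1979).

**Lemma A.2.** *Let $X_1,\dots,X_4$ be bounded self-adjoint operators, not necessarily commuting, and let $R(x)=\sum_i(X_i-x_i)^2$. For positive $V\in\mathcal S_1$ and $t>0$,*

$$
\int_{\mathbb R^4}\operatorname{tr}\bigl(Ve^{-tR(x)}\bigr)\,dx\le\pi^2t^{-2}\operatorname{tr}V .
$$

**Proof.** By the Lie product formula, $e^{-tR(x)}$ is the norm limit of the contractions

$$
\Pi_l(x)=\Bigl(\prod_{i=1}^4e^{-(t/l)(X_i-x_i)^2}\Bigr)^l .
$$

Write each factor as $\mathbb E\,e^{\mathrm i\xi(X_i-x_i)}$, using independent $N(0,2t/l)$ variables $\xi$. Then $\Pi_l(x)=\mathbb E(e^{-\mathrm i\zeta\cdot x}W)$, where $\zeta$ has the $N(0,2tI_4)$ distribution and $W$ is a random unitary operator that does not involve $x$.

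For $\delta>0$, the function $\gamma(\zeta)=\int e^{-\delta|x|^2-\mathrm i\zeta\cdot x}dx$ is positive. Therefore

$$
\Bigl|\int e^{-\delta|x|^2}\operatorname{tr}(V\Pi_l(x))\,dx\Bigr|=\bigl|\mathbb E\,\gamma(\zeta)\operatorname{tr}(VW)\bigr|\le\mathbb E\,\gamma(\zeta)\operatorname{tr}V=\frac{\pi^2\operatorname{tr}V}{(t+\delta)^2}.
$$

Let $l\to\infty$ by dominated convergence, and then let $\delta\downarrow0$ by monotone convergence. ∎

## References

Aleksandrov, A.B. and Peller, V.V. (2026). Functions of $\boldsymbol S_p$-almost commuting unitary operators and contractions. An extension of the Carey–Pincus trace formula. arXiv:2611.01149.

Brézis, H. and Strauss, W.A. (1973). Semi-linear second-order elliptic equations in $L^1$. *J. Math. Soc. Japan* **25** 565–590.

Carey, R.W. and Pincus, J.D. (1974). An exponential formula for determining functions. *Indiana Univ. Math. J.* **23** 1031–1042.

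Carey, R.W. and Pincus, J.D. (1985). Principal currents. *Integral Equations Operator Theory* **8** 614–640.

Carey, R.W. and Pincus, J.D. (1999). Joint torsion of Toeplitz operators with $H^\infty$ symbols. *Integral Equations Operator Theory* **33** 273–304.

Donaldson, S.K. (1985). Anti self-dual Yang–Mills connections over complex algebraic surfaces and stable vector bundles. *Proc. London Math. Soc.* **50** 1–26.

Douglas, R.G. and Yan, K. (1992). A multi-variable Berger–Shaw theorem. *J. Operator Theory* **27** 205–217.

Ekeland, I. (1974). On the variational principle. *J. Math. Anal. Appl.* **47** 324–353.

Helton, J.W. and Howe, R.E. (1973). Integral operators: commutators, traces, index and homology. *Lecture Notes in Math.* **345** 141–209. Berlin: Springer.

Helton, J.W. and Howe, R.E. (1975). Traces of commutators of integral operators. *Acta Math.* **135** 271–305.

Kempf, G. and Ness, L. (1979). The length of vectors in representation spaces. *Lecture Notes in Math.* **732** 233–243. Berlin: Springer.

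Misra, G., Pramanick, P. and Sinha, K.B. (2020). A trace inequality for commuting tuple of operators. arXiv:2012.11115.

Ouyang, Y., Spector, D. and Stockdale, C.B. (2026). A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\mathbb R^n$. arXiv:2608.18068.

Pincus, J.D. (1968). Commutators and systems of singular integral equations, I. *Acta Math.* **121** 219–249.

Pincus, J.D. and Xia, D. (1991). A trace formula for subnormal operator tuples. *Integral Equations Operator Theory* **14** 390–398.

Pincus, J.D. and Zhou, S. (1994). Principal currents for a pair of unitary operators. *Mem. Amer. Math. Soc.* **109**, no. 522.

Ray, D.B. and Singer, I.M. (1973). Analytic torsion for complex manifolds. *Ann. of Math.* **98** 154–177.

Simon, B. (1979). *Functional Integration and Quantum Physics*. New York: Academic Press.

Sugahara, Y. (2026). The Helton–Howe measure of almost normal Toeplitz operators. arXiv:2602.07504.
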